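\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\ud}{\,\mathrm{d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Global existence for six bodies]{Almost sure global existence for the Newtonian six-body problem in dimensions four and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Six point masses in $\R^d$, $d\ge4$, attract each other by the inverse square law. We show that, for every choice of positive masses, Lebesgue almost every initial condition gives a solution defined for all times. In particular, the non-collision singularities of this system form a null set.
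\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Setting of the problem}

The motion of $N$ bodies with masses $m_i>0$ and positions $q_i\in\R^d$ under Newton's law is governed by
\begin{equation}\label{eq:newton}
\ddot q_i=\sum_{j\ne i}m_j\frac{q_j-q_i}{r_{ij}^3},\qquad r_{ij}:=|q_i-q_j|,\qquad i=1,\dots,N.
\end{equation}
As is customary in celestial mechanics, the force law does not depend on $d$. A motion of $N$ bodies can span up to $2(N-1)$ dimensions relative to its center of mass; see Albouy and Chenciner~\cite{AC}.

The energy $H=K-U$ and the angular momentum $L$ are conserved, where
\[
K:=\frac12\sum_i m_i|\dot q_i|^2,\qquad U:=\sum_{i<j}\frac{m_im_j}{r_{ij}},\qquad L:=\sum_i m_i\,q_i\wedge\dot q_i .
\]
If $q(t)$ is a solution, so is $V^2q(t/V^3)$ for every $V>0$. Thus a speed $V$ comes with a natural length $V^{-2}$ and a natural time $V^{-3}$.

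An initial condition with distinct positions determines a solution on a maximal interval $(T_-,T_+)$. When $T_+<\infty$ the solution has a \emph{singularity}. It is a \emph{collision} if $q(t)$ has a limit as $t\to T_+$, and a \emph{non-collision singularity} otherwise.

\subsection{Statement of the results}

\begin{mainthm}[Almost sure global existence]\label{thm:main}
Let $N=6$, $d\ge4$ and $m_1,\dots,m_6>0$. The set of initial conditions in $\R^{6d}\times\R^{6d}$ for which the solution of~\eqref{eq:newton} is not defined on all of $\R$ has Lebesgue measure zero.
\end{mainthm}

\begin{rem}
Whether the singular initial conditions of the $N$-body problem form a null set is the first question on Simon's list~\cite{Simon}. Collisions form a null set for every $N$, by work of Saari~\cite{Saari71,Saari73}; see Fleischer and Knauf~\cite{FK} and Duignan and Quaschner~\cite{DQ} for more general potentials. Painlev\'e~\cite{Painleve} proved that three bodies have no other singularities. The question for four bodies was answered by Saari~\cite{Saari77}; see also Knauf~\cite{Knauf}. Recently Quaschner~\cite{Quaschner} treated larger systems that split into weakly coupled subsystems, under conditions which include that a subsystem with a non-collision singularity has at most four bodies. Theorem~\ref{thm:main} makes no assumption on the form of the singularity. All six bodies may take part in it.
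\end{rem}

\begin{rem}
Non-collision singularities do occur. By von Zeipel's theorem~\cite{Zeipel,McGehee}, they become unbounded in finite time. Xia~\cite{Xia} constructed them for five bodies in $\R^3$; see~\cite{SX} for $N\ge5$. Planar examples are due to Gerver~\cite{Gerver} for many bodies, and to Xue~\cite{Xue} and Gerver, Huang and Xue~\cite{GHX} for four. These are also solutions in every higher dimension.
\end{rem}

\begin{rem}
The theorem does not cover six bodies in $\R^3$, whose initial conditions form a null subset of those in $\R^4$. The main volume estimate of the proof gives at best $V^{7-2d+o(1)}$ for events at speed $V$. For $d=3$ this misses by one power of $V$, and we leave that case open.
\end{rem}

\subsection{Summary of the proof}

We show that a singular solution spends a definite amount of time in sets of very small phase volume, and then apply Liouville's theorem. This general strategy is due to Saari~\cite{Saari71,Saari77} and was made systematic by Fleischer and Knauf~\cite{FKw,FK}.

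\textbf{Step 1: Removal of collisions.} We use the following known result.

\begin{thm}[Improbability of collisions]\emph{\cite{Saari71,Saari73,FK}}\label{thm:coll}
For all $N\ge2$, $d\ge2$ and positive masses, the initial conditions of~\eqref{eq:newton} such that $T_+<\infty$ and $\lim_{t\to T_+}q(t)$ exists form a set of Lebesgue measure zero.
\end{thm}

\textbf{Step 2: Ejections and records.} An \emph{ejection} at level $V$ is the separation of two bodies, at a speed much larger than $V$, from a distance $V^{-2}$. In Section~\ref{sec:ejections} we prove that before the first such event all bodies travel at speed $O(V)$, up to displacements of size $O(V^{-2})$. This allows us to select, on each non-collision singularity, infinitely many dyadic \emph{record} levels $V$. At a record there is an ejection, and all positions and mean velocities are $O(V)$.

\textbf{Step 3: Decomposition into clusters.} Conservation of energy requires a second close pair during an ejection. In Section~\ref{sec:clusters} we discard the solutions that have a further independent close pair. The remaining ones consist of five clusters, namely a tight binary and four single bodies, two of which are flying apart. Conservation of $H$ and $L$ bounds the flux through such states by $V^{13-2d}$. In dimension four this is $V^5$, so much more is needed.

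\textbf{Step 4: The next encounter.} A singular solution must go on to another close encounter. In Section~\ref{sec:flight} we give an explicit condition that excludes this. Its main part is a lower bound on the products $|J_P||J_Q|$ of the angular momenta of two different pairs of clusters. It allows intermediate passages at all distances down to $V^{-2}$, up to logarithms. The condition fails only on a fraction $V^{-6+o(1)}$ of the states, even after restricting to bounded total angular momentum. The Borel--Cantelli lemma then finishes the proof.

\subsection{Notational conventions}

From now on $N=6$ and $d\ge4$. We write $\|q\|^2:=\sum m_i|q_i|^2$. For a partition $\cC$ of the bodies, $\Pi_\cC$ replaces each $q_i$ by the center of mass of its block. It is an orthogonal projection for $\|\cdot\|$, and forces inside a block do not contribute to $\Pi_\cC\ddot q$.

The letter $V$ denotes a large power of two, and
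\[
\delta=\delta_V:=V^{-2},\qquad h=h_V:=V^{-3}.
\]
Constants $C$, and those implicit in $\lesssim$, $\simeq$ and $O(\cdot)$, may depend on the masses, on $d$, and on the objects $\cK,T,\Theta$ fixed below. They never depend on $V$ or on the solution. Constants written $C_m$ depend on the masses only. The Lebesgue measure of a set $E$ is $|E|$.

\section{Preliminaries}

\subsection{Reductions}

By Galilean invariance and Fubini's theorem, we may fix the center of mass at rest at the origin. Let $\cK$ be a compact subset of the resulting phase space, from which collision configurations are excluded, and let $T\ge1$. Set
\[
A:=\{\text{data in }\cK:\ T_+\le T\text{ and }q(t)\text{ has no limit as }t\to T_+\}.
\]
By Theorem~\ref{thm:coll} and time reversal, it suffices to prove $|A|=0$.

Solutions starting in $\cK$ have uniformly bounded velocities for a uniform short time. For large $V$ they therefore exist on $[0,8h]$ and satisfy
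\begin{equation}\label{eq:initial}
\|q(t)-q(s)\|\le\delta,\qquad |r_{ij}(t)-r_{ij}(s)|\le\delta,\qquad s,t\in[0,8h].
\end{equation}
They also satisfy $|H|+|L|\lesssim1$. Put $C_0:=1+\sum_{i<j}m_im_j$. Since $K=U+H$, for large $V$ we have at every time
\begin{equation}\label{eq:energy}
K>C_0V^2\quad\Longrightarrow\quad \min_{i\ne j}r_{ij}<\delta .
\end{equation}
We fix a number $\Theta\ge100$. It will be required to be large in a few places, always in terms of the masses alone.

\begin{lem}[Occupation time]\label{lem:occupation}
Let $E$ be a Borel subset of phase space and $\tau>0$. The initial conditions whose solutions spend total time at least $\tau$ in $E$ during $[0,\min(T,T_+))$ form a set of measure at most $T|E|/\tau$.
\end{lem}

\begin{proof}
The time $t$ map is injective and preserves volume on its domain. Hence the data that lie in $E$ at time $t$ have measure at most $|E|$. Integrate over $t\in[0,T]$ and use Chebyshev's inequality.
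\end{proof}

\subsection{The asymptotic velocity of a Kepler orbit}

The outgoing asymptotic velocity of a hyperbolic Kepler orbit is a classical first integral. We need it in explicit form. Fix $\mu>0$. For $y,w\in\R^d$ let $r:=|y|$, $\nu:=(|w|^2-2\mu/r)^{1/2}$, and
\begin{equation}\label{eq:a}
a(y,w):=w-\mu\,\frac{w+\nu y/r}{\nu^2r+\nu\,y\cdot w+\mu}.
\end{equation}

\begin{lem}\label{lem:kepler}
In a region where $y\cdot w\ge0$, $|w|\simeq V$ and $|y|\gtrsim V^{-1}$, we have for large $V$
\begin{equation}\label{eq:a-bounds}
|a-w|\lesssim\frac1{V|y|},\qquad |\partial_wa-\mathrm{Id}|\lesssim\frac1V .
\end{equation}
If $(y,\dot y)$ stays in this region and $\ddot y=-\mu y/|y|^3+f$, then $\frac{\mathrm d}{\mathrm dt}a(y,\dot y)=(\partial_wa)f$.
\end{lem}

\begin{proof}
We have $\nu\simeq V$ and $|\partial_w\nu|\lesssim1$. The denominator in~\eqref{eq:a} is $\simeq V^2r$, and its $w$-derivative is $O(Vr)$. This gives~\eqref{eq:a-bounds}.

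For the last claim it suffices to treat $f=0$, in which case $\nu$ is constant. Let $D:=\nu r+y\cdot w$ and $W:=Dw-\mu y/r$, so that $a=\nu W/(\nu D+\mu)$. Then
\[
\dot D=\nu\dot r+\nu^2+\frac\mu r=\frac{\nu D+\mu}{r},\qquad
\dot W=\frac{\nu D}{r}\,w-\frac{\mu y}{r^3}(D-r\dot r)=\frac\nu r\,W .
\]
Thus $W$ and $\nu D+\mu$ solve the same scalar linear equation, and $a$ is constant.
\end{proof}

\subsection{Volume estimates at small angular momentum}\label{ssec:volume}

Fix masses $M_0,M_3,M_4,M_5>0$ and distinct nonzero numbers $\kappa_1,\kappa_2$. Our variables are the seven vectors
\[
x_3,\ x_4,\ x_5,\ v_3,\ v_4,\ v_5,\ a\in\R^d .
\]
We set $x_1=x_2=0$, $v_1=\kappa_1a$ and $v_2=\kappa_2a$. Let $\cP$ be the set of the nine pairs in $\{1,\dots,5\}$ other than $\{1,2\}$. For $P=\{\alpha,\beta\}\in\cP$ with $\alpha<\beta$, put
\begin{equation}\label{eq:pairs}
x_P:=x_\alpha-x_\beta,\qquad v_P:=v_\alpha-v_\beta,\qquad J_P:=x_P\wedge v_P .
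\end{equation}
With sums over $\alpha\in\{3,4,5\}$, define
\begin{equation}\label{eq:Lambda}
\Lambda:=\sum M_\alpha x_\alpha\wedge v_\alpha-\frac{\big(\sum M_\alpha x_\alpha\big)\wedge\big(\sum M_\alpha v_\alpha\big)}{M_0+M_3+M_4+M_5}.
\end{equation}
This is the angular momentum of four point masses about their center of mass, written in coordinates relative to the mass $M_0$. It has the form $\sum g_{\alpha\beta}\,x_\alpha\wedge v_\beta$ with $g$ symmetric and positive definite. Fix a ball $\bB$ centered at the origin. Let $\Omega_\gamma$ be the set where all seven vectors lie in $\bB$ and $|\Lambda|\le\gamma$.

\begin{lem}\label{lem:volume}
Let $1\le\theta<2$, $0<\gamma,\epsilon\le\frac12$, and let $P\ne Q$ be in $\cP$. Then, with constants depending on $\theta$ and $\bB$,
\begin{align}
\big|\Omega_\gamma\cap\{|x_P|\le\epsilon\}\big|&\lesssim\gamma^{3d-6}\epsilon^3,\label{eq:vol1}\\
\big|\Omega_\gamma\cap\{|J_P|(|x_P|+|v_P|)\le\epsilon\}\big|&\lesssim\gamma^{3d-6}\epsilon^\theta,\label{eq:vol2}\\
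\big|\Omega_\gamma\cap\{|J_P||J_Q|\le\epsilon|x_P|\}\big|&\lesssim\gamma^{3d-6}\epsilon^\theta\log(1/\gamma).\label{eq:vol3}
\end{align}
\end{lem}

\begin{proof}
\textbf{Step 1.} (Reduction to $d=3$.) For almost every $x=(x_3,x_4,x_5)$ we have $\Delta(x):=|x_3\wedge x_4\wedge x_5|>0$. Let $E$ be the span of these three vectors. For a unit vector $n\perp E$, the condition $|\Lambda|\le\gamma$ implies
\[
\Big|\sum_{\alpha,\beta}g_{\alpha\beta}\,(v_\beta\cdot n)\,x_\alpha\Big|\le\gamma .
\]
This confines $(v_\beta\cdot n)_{\beta=3,4,5}$ to a set of volume $O(\gamma^3/\Delta)$. Integrating the components of $v_3,v_4,v_5,a$ orthogonal to $E$ therefore gives a factor $O((\gamma^3/\Delta)^{d-3})$.

All the inequalities defining our sets persist when $v_3,v_4,v_5,a$ are projected onto $E$. The measure of the admissible projections is an $O(d)$-invariant function of $x$. For invariant $F\ge0$, successive polar coordinates give the Blaschke--Petkantschin formula
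\[
\int_{(\R^d)^3}F\ud x=c_d\int_{(\R^3)^3}F\,\Delta^{d-3}\ud x .
\]
The powers of $\Delta$ cancel. It thus suffices to prove the three bounds for $d=3$, where the required power is $\gamma^3$.

\textbf{Step 2.} (Three elementary bounds in $\R^3$.) We identify $\wedge$ with the cross product. All integrals below are over bounded sets. Uniformly over affine lines $\ell$ and vectors $c$,
\begin{gather}
\int\dist(v,\ell)^{-\theta}\ud v\lesssim1,\qquad \int\frac{\mathrm dv}{|x\wedge v-c|}\lesssim\frac1{|x|},\label{eq:elem1}\\
\big|\{(x,v):|x\wedge v-c|\le\gamma\}\big|\lesssim\frac{\gamma^3}{\gamma+|c|}.\label{eq:elem2}
\end{gather}
The first bound holds since $\theta<2$. The second follows from it, since $|x\wedge v-c|\ge|x|\dist(v,\ell)$ for a suitable line $\ell$ parallel to $x$. In~\eqref{eq:elem2}, the admissible $v$ for a given $x$ have measure $O(\gamma^2/|x|^2)$. There are none unless $|c\cdot x|\le\gamma|x|$, which confines $x/|x|$ to a band of area $O(\min(1,\gamma/|c|))$. Integration in $x$ proves~\eqref{eq:elem2}.

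\textbf{Step 3.} (One pair.) Apply the same invertible linear substitution to $(x_3,x_4,x_5)$ and to $(v_3,v_4,v_5)$, chosen so that $\Lambda=\sum_{i=1}^3x^i\wedge v^i$ and $x^1$ is a multiple of $x_P$. Then $v_P$ is a linear combination of $v^1$ and $a$, with a nonzero coefficient of $v^1$. Integrate in $(x^3,v^3)$ by~\eqref{eq:elem2}, then in $v^2$ by~\eqref{eq:elem1}, and then in $x^2$. Uniformly in $(x^1,v^1,a)$, we get
\begin{equation}\label{eq:two-free}
\big|\{(x^2,v^2,x^3,v^3):|\Lambda|\le\gamma\}\big|\lesssim\gamma^3 .
\end{equation}
This proves~\eqref{eq:vol1}. By~\eqref{eq:elem1} and scaling, the integral of $|x\wedge v|^{-\theta}$ over $|x|+|v|\le\rho$ is $O(\rho^{6-2\theta})$. Since $3\theta<6$, a dyadic sum shows that $|x\wedge v|^{-\theta}(|x|+|v|)^{-\theta}$ is locally integrable. Chebyshev's inequality gives~\eqref{eq:vol2}.

\textbf{Step 4.} (Two pairs.) Let $\sigma_P:=|J_P|/|x_P|=\dist(v_P,\R x_P)$. By Chebyshev's inequality, \eqref{eq:vol3} follows from
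\begin{equation}\label{eq:two-pairs}
\int_{\Omega_\gamma}\sigma_P^{-\theta}\,\sigma_Q^{-\theta}\,|x_Q|^{-\theta}\lesssim\gamma^3\log(1/\gamma).
\end{equation}

Suppose first that the two pairs are $\{1,\beta\}$ and $\{2,\beta\}$. Then $x_P=x_Q$, and the integrand depends only on $(x^1,v^1,a)$. We apply~\eqref{eq:two-free}. Since $\kappa_1\ne\kappa_2$, we may replace $(v^1,a)$ by the independent variables $(v_P,v_Q)$. The remaining integral is finite by~\eqref{eq:elem1}.

In all other cases $x_P$ and $x_Q$ are independent linear forms. Complete them by a third form $x^3$ such that
\[
\Lambda=\Lambda_2+x^3\wedge v^3,\qquad \Lambda_2=\sum_{R,S\in\{P,Q\}}G_{RS}\,x_R\wedge(v_S-\kappa_Sa).
\]
Here $G$ is positive definite and $\kappa_S$ is the coefficient of $a$ in $v_S$. Integration in $(x^3,v^3)$ gives the weight $\gamma^3/(\gamma+|\Lambda_2|)$. We take $x_P,x_Q,v_P,v_Q,a$ as the remaining variables.

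If $P$ or $Q$ meets $\{1,2\}$, then $(\kappa_P,\kappa_Q)\ne0$. So the part of $\Lambda_2$ depending on $a$ is $X\wedge a$, where $X$ is a fixed nontrivial linear combination of $x_P$ and $x_Q$. We integrate in $a$, and then in $v_P$ and $v_Q$, using~\eqref{eq:elem1}. What remains is $\gamma^3\iint|X|^{-1}|x_Q|^{-\theta}\ud x_P\ud x_Q$, and the integral is finite because $\theta+1<3$.

Finally let $P,Q\subset\{3,4,5\}$. These pairs share an index, and $\Lambda_2$ is the angular momentum of the points $3,4,5$ about their own center of mass. Hence $|G_{PQ}|=M_\alpha M_\beta/(M_3+M_4+M_5)\ne0$, where $\alpha,\beta$ are the two indices that are not shared. Write $v_Q=t\,x_Q/|x_Q|+v_Q^\perp$. Then $\sigma_Q=|v_Q^\perp|$, while $\Lambda_2$ is affine in $t$, with slope of length $|G_{PQ}|\dist(x_P,\R x_Q)$. Therefore
\[
\int\frac{\mathrm dt}{\gamma+|\Lambda_2|}\lesssim\frac{\log(1/\gamma)}{\dist(x_P,\R x_Q)} .
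\]
Integrating in $v_Q^\perp$, $v_P$, $x_P$ and $x_Q$, in this order, we obtain~\eqref{eq:two-pairs}.
\end{proof}

\section{Ejections and records}\label{sec:ejections}

In this section $q$ is a solution with initial condition in $A$, and $V$ is large.

\subsection{The speed of the bodies before an ejection}

\begin{defn}[Ejection]
An interval $[s,t]\subset[0,T_+)$ is an \emph{ejection at level $V$} if $t-s\le7h$ and, for some pair of bodies,
\[
r_{ij}(s)\le\delta,\qquad r_{ij}(t)\ge\Theta\delta .
\]
We let $e_V$ be the first time at which such an ejection ends. If there is none, we set $e_V:=T_+$.
\end{defn}

By~\eqref{eq:initial} we have $e_V>8h$.

\begin{lem}\label{lem:second-pair}
At some time during an ejection of $\{i,j\}$ at level $V$, a different pair of bodies is at distance less than $\delta$.
\end{lem}

\begin{proof}
By the mean value theorem, there is a time in the ejection with $r_{ij}\ge\delta$ and $\dot r_{ij}\ge(\Theta-1)V/7$. For large $\Theta$ we have $K>C_0V^2$ at this time, and~\eqref{eq:energy} applies.
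\end{proof}

\begin{prop}[Speed limit]\label{prop:speed}
For all $s,t\in[0,e_V)$,
\[
\|q(t)-q(s)\|\lesssim V|t-s|+\delta .
\]
\end{prop}

\begin{proof}
Rescale so that $V=\delta=h=1$, and fix $b\in[8,e_V)$. Set
\[
u(t):=q(t+1)-q(t),\qquad u_{ij}:=u_i-u_j,\qquad S:=\max_{0\le t\le b-1}\|u(t)\| .
\]
The constants in this proof depend only on the masses and on $\Theta$.

\textbf{Step 1.} We claim that for each $t\in[6,b-1]$ there are $t_*\in[t-6,t-1]$ and a partition $\cC$ with the following properties. On $[t_*,t_*+1]$, each block of $\cC$ has diameter at most $5\Theta$, and bodies in different blocks are at distance at least $1$. Moreover,
\begin{equation}\label{eq:sticky}
\|q(s)-q(s')\|\le\|u(t_*)\|+C,\qquad s,s'\in[t,t+1].
\end{equation}

For $s\in[t-6,t+1]$, join $i$ and $j$ by an edge if $r_{ij}\le1$ at some time of $[t-6,s]$. Let $\cC(s)$ be the partition into connected components. Bodies in different blocks have distance greater than $1$ at time $s$. Since no ejection ends at $s$, each edge has length less than $\Theta$, and so each block has diameter at most $5\Theta$.

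The partition becomes coarser as $s$ increases, so it changes at most five times. Let $z(s):=\Pi_{\cC(s)}q(s)$, so that $\|q-z\|\le C$. Between changes, $\|\ddot z\|\le C$. At a change, $z$ jumps by at most $C$, and $\|\dot z\|$ does not increase because the range of the projection shrinks.

One of the six open unit intervals into which $(t-6,t)$ is divided contains no change. Call it $(t_*,t_*+1)$, and let $\cC$ be the partition on it. On this interval $\|\dot z\|\le\|\Pi_\cC u(t_*)\|+C$. Hence $\|\dot z\|\le\|u(t_*)\|+C$ up to time $t+1$, and~\eqref{eq:sticky} follows.

By~\eqref{eq:sticky} and~\eqref{eq:initial}, it remains to bound $S$ independently of $b$. We suppose that $S$ is large and derive a contradiction.

\textbf{Step 2.} By~\eqref{eq:initial}, the maximum $S$ is attained at a time $t\ge6$. Step 1 gives $t_*$ and $\cC$ with $\|u(t_*)\|\ge S-C$. We now sort the bodies by their mean velocities $u_i(t_*)$.

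Since the center of mass is at rest, $D:=\max|u_{ij}(t_*)|\simeq S$. Fix a small $\varrho\in(0,\frac12)$, to be chosen in terms of the masses. There are fifteen numbers $|u_{ij}(t_*)|$, and one of them is $D$. So for some $g=\varrho^lD$ with $1\le l\le15$, none of them lies in $(\varrho g,g]$. The relation $|u_{ij}(t_*)|\le\varrho g$ is then an equivalence relation with at least two classes. Let $\Pi$ be the projection associated with these classes. We have
\[
g\simeq S,\qquad \|(1-\Pi)u(t_*)\|\le C_m\varrho g .
\]
Call a pair \emph{mixed} if its bodies belong to different classes. Mixed pairs satisfy $|u_{ij}(t_*)|>g$. Bodies in one block of $\cC$ satisfy $|u_{ij}(t_*)|\le10\Theta<g$. Consequently $r_{ij}\ge1$ on $[t_*,t_*+1]$ for every mixed pair.

\textbf{Step 3.} Let $t_0\in[0,t_*]$ be the smallest time such that all mixed pairs satisfy
\begin{equation}\label{eq:backward}
r_{ij}(t)\ge1,\qquad |u_{ij}(t)-u_{ij}(t_*)|\le g/2,\qquad t\in[t_0,t_*].
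\end{equation}
For a mixed pair, the component of $q_i-q_j$ along $u_{ij}(t_*)$ increases by at least $g/2\ge1$ at each unit time step within $[t_0,t_*+1]$. Also $r_{ij}\ge1$ on this interval. Thus the sum of $r_{ij}^{-2}$ along any arithmetic progression of step one in the interval is bounded by an absolute constant. It follows that
\[
\int_{t_0}^{t_*+1}r_{ij}^{-2}\ud t\le C .
\]
Hence $\Pi\dot q$ varies by at most $C$ on $[t_0,t_*+1]$, and $\|\Pi u(t)-\Pi u(t_*)\|\le C$ for $t\in[t_0,t_*]$. Since $\|u(t)\|\le S\le\|u(t_*)\|+C$, we obtain
\[
\|(1-\Pi)u(t)\|^2\le S^2-\|\Pi u(t)\|^2\le\|(1-\Pi)u(t_*)\|^2+CS .
\]
Therefore $|u_{ij}(t)-u_{ij}(t_*)|\le C_m\varrho g+C\sqrt S\le g/4$, if first $\varrho$ is small and then $S$ is large.

We also have $r_{ij}(t)>1$ on $[t_0,t_*]$ for mixed pairs. Otherwise $r_{ij}(t+1)\ge g/2-1\ge\Theta$, and $[t,t+1]$ would be an ejection. So both inequalities in~\eqref{eq:backward} are strict, which forces $t_0=0$. But then $|u_{ij}(0)|\ge g/2$ for mixed pairs, contrary to~\eqref{eq:initial}.
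\end{proof}

\subsection{Records}

\begin{defn}[Record]
A level $V$ is a \emph{record} if $e_V+3h_V<T_+$ and
\[
e_V+3h_V\le e_{V'}+3h_{V'}\qquad\text{for all dyadic }V'>V .
\]
\end{defn}

\begin{lem}\label{lem:record}
There are infinitely many records. Each record $V$ has the following properties.
\begin{enumerate}
\item[(R1)] For $s,t\in[0,e_V+h]$ we have $\|q(t)-q(s)\|\lesssim V|t-s|+\delta$. In particular, $\|q(t)\|\lesssim V$.
\item[(R2)] There are two different pairs of bodies, each of which is at distance less than $\delta$ at some time of $[e_V,T_+)$.
\end{enumerate}
\end{lem}

\begin{proof}
Velocities are bounded on compact subintervals of $[0,T_+)$, so $e_V+3h_V\to T_+$ as $V\to\infty$. Suppose that $e_V+3h_V\ge T_+$ for all large $V$. By Proposition~\ref{prop:speed}, the oscillation of $q$ on $[T_+-4h_{V/2},\,T_+-4h_V]$ is then $O(V^{-2})$. Summing over dyadic $V$, we see that $q$ has a limit at $T_+$, contrary to the definition of $A$. Thus $e_V+3h_V<T_+$ for infinitely many $V$. Every tail of this sequence therefore attains its infimum, and does so at a record.

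Let $V$ be a record and let $V'\ge2V$. Since $h_{V'}\le h/8$,
\[
e_{V'}-7h_{V'}\ge e_V+3h-10h_{V'}>e_V+h .
\]
Taking $V'=2V$ in Proposition~\ref{prop:speed} gives (R1). Taking for $V'$ a larger record, we get an ejection at level $V'$ contained in $[e_V,T_+)$. Lemma~\ref{lem:second-pair} then gives (R2).
\end{proof}

\section{Decomposition into clusters}\label{sec:clusters}

Let $V$ be a large record of a solution starting in $A$. Write $e:=e_V$ and $I:=[e-7h,e+h]$. Let $\{i,j\}$ be a pair ejected at time $e$, and let $\{i',j'\}$ be a second pair given by Lemma~\ref{lem:second-pair}. The graph on the six bodies with these two edges has four connected components, which we call \emph{groups}. By (R1), each group has diameter $O(\delta)$ throughout $I$.

We say that the record is \emph{crowded} if two bodies from different groups are within distance $V^{-3/4}$ at time $e$.

\subsection{Crowded records}

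The first step below localizes the Lagrange--Jacobi identity to clusters, as in the proof of von Zeipel's theorem~\cite{McGehee}.

\begin{lem}\label{lem:crowded}
The points of $A$ for which $V$ is a crowded record are contained in a set of measure $O(V^{31/4-2d})$.
\end{lem}

\begin{proof}
\textbf{Step 1.} We show that $K\lesssim V^2$ on a subset of $I$ of measure at least $h/2$.

By (R1), mutual distances vary by at most $C\delta$ on $I$. Join the bodies that are at distance at most $(C+1)\delta$ at time $e$, and let $\Pi$ be the projection associated with the connected components. Throughout $I$, these components have diameter $O(\delta)$ and mutual distance at least $\delta$. So $\|\Pi\ddot q\|\lesssim V^4$ on $I$, and (R1) gives $\|\Pi\dot q\|\lesssim V$.

Let $\zeta:=(1-\Pi)q$, so that $\|\zeta\|\lesssim\delta$. In the mass scalar product of $\zeta$ and $\ddot q$, internal forces contribute $-U+O(V^2)$ and the other forces contribute $O(\delta V^4)=O(V^2)$. Thus
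\[
\frac12\frac{\mathrm d^2}{\mathrm dt^2}\|\zeta\|^2=2K-U+O(V^2)=K+O(V^2).
\]
Multiply by a nonnegative cut-off at scale $h$, supported in $I$ and equal to $1$ on $[e-h,e]$. After two integrations by parts,
\[
\int_{e-h}^eK\ud t\lesssim\delta^2/h+V^2h\lesssim V^2h .
\]
Chebyshev's inequality proves the claim.

\textbf{Step 2.} We estimate the volume of the states that can occur at these times. There are finitely many choices of groups, so we fix one. Let $Z,X_3,X_4,X_5$ be the centers of the groups, labelled so that $|X_3-Z|\lesssim V^{-3/4}$. As coordinates we use $x_\alpha=X_\alpha-Z$, $v_\alpha=\dot x_\alpha$, and two normalized Jacobi vectors $\xi_1,\xi_2$ internal to the groups, with velocities $\eta_1,\eta_2$. Then
\[
|\xi_1|+|\xi_2|\lesssim\delta,\qquad |x_3|\lesssim V^{-3/4},\qquad |\eta_1|+|\eta_2|+|x_\alpha|+|v_\alpha|\lesssim V .
\]
Since $L=\xi_1\wedge\eta_1+\xi_2\wedge\eta_2+\Lambda$, with $\Lambda$ as in~\eqref{eq:Lambda}, we have $|\Lambda|\lesssim1$.

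When all other variables are fixed, $|H|\lesssim1$ confines $|\eta_1|^2$ to an interval of bounded length. So $\eta_1$ ranges over a set of volume $O(V^{d-2})$. The variables $\xi_1,\xi_2,\eta_2$ contribute $O(\delta^{2d}V^d)$. For the remaining ones, we divide all $x_\alpha,v_\alpha$ by $V$ and apply~\eqref{eq:vol1} with $\gamma\simeq V^{-2}$ and $\epsilon\simeq V^{-7/4}$. The variable $a$ plays no role here. This contributes $O(V^{6d}V^{-2(3d-6)}V^{-21/4})=O(V^{27/4})$.

The total volume is $O(V^{19/4-2d})$. Lemma~\ref{lem:occupation} with $\tau=h/2$ completes the proof.
\end{proof}

\subsection{Departure states}

We next consider partitions into five \emph{clusters}: one pair $B$, called the binary, and four single bodies. The clusters are labelled $1,\dots,5$, and the binary may have any label. We denote their masses by $M_\alpha$ and their centers by $X_\alpha$, and we put
\[
y:=X_1-X_2,\qquad w:=\dot y .
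\]

\begin{defn}[Departure state]\label{def:departure}
A point of phase space, together with a labelled partition as above, is a \emph{departure state} if
\begin{gather*}
\diam B\le\delta,\qquad V^{-1}\le|y|\le2V^{-1},\qquad \frac{y\cdot w}{|y|}\ge\frac{\Theta V}{40},\qquad |y\wedge w|\le\frac{C_1}V,\\
|X_\alpha-X_\beta|\ge\tfrac14V^{-3/4}\quad\text{for }\{\alpha,\beta\}\in\cP,\qquad
|X_\alpha|+|\dot X_\alpha|\le C_1V,\qquad |H|+|L|\le C_1 .
\end{gather*}
\end{defn}

The constant $C_1$ is fixed by the next lemma.

\begin{lem}\label{lem:departure}
If $C_1$ is large enough and the record $V$ is not crowded, there are a labelled partition, a time $t_1\le e$, and a set of times $t\in[t_1,T_+)$ of measure $\gtrsim V^{-2}$ with the following property. At each of these times the solution is in a departure state, and bodies in different clusters are at distance at least $\delta$ throughout $[t_1,t]$.
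\end{lem}

\begin{proof}
\textbf{Step 1.} (Choice of the clusters.) The binary might exchange members during the ejection. To allow for this we interpolate between cluster coordinates, a device in the spirit of Graf~\cite{Graf}.

Let $\chi:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. If the group of $i$ and $j$ contains a third body $l$, set
\[
\tilde q_i:=q_i+\chi(r_{il}/\delta)\,\frac{m_l}{m_i+m_l}\,(q_l-q_i),
\]
and define $\tilde q_j$ in the same way. Otherwise set $\tilde q_i:=q_i$ and $\tilde q_j:=q_j$. The vector $\tilde y:=\tilde q_i-\tilde q_j$ satisfies
\[
\big||\tilde y|-r_{ij}\big|\le4\delta,\qquad |\dot{\tilde y}|\le C_m\sqrt K .
\]
During the ejection, $|\tilde y|$ grows from at most $5\delta$ to at least $(\Theta-4)\delta$ within time $7h$. So at some $t_1\in[e-7h,e]$,
\begin{equation}\label{eq:t1}
|\tilde y|\ge\frac{\Theta\delta}2,\qquad \frac{\mathrm d}{\mathrm dt}|\tilde y|\ge\frac{\Theta V}{20}.
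\end{equation}
For large $\Theta$, \eqref{eq:energy} gives a pair $B$ at distance less than $\delta$ at time $t_1$. It is not $\{i,j\}$. Since the record is not crowded, it lies in one group.

If the group of $i$ and $j$ is a triple, then $B$ is $\{i,l\}$ or $\{j,l\}$, and $l$ is at distance more than $2\delta$ from the remaining body. Otherwise $B=\{i',j'\}$ is itself a group. In both cases we let clusters $1$ and $2$ be those containing $i$ and $j$. Then $\tilde y=y$ near $t_1$, and clusters $3,4,5$ are the other three groups.

\textbf{Step 2.} (Separation.) Let $[t_1,t^*)$ be the largest interval, with $t^*\le\min(t_1+V^{-2},T_+)$, on which
\begin{equation}\label{eq:boot-dep}
\diam B\le2\delta,\qquad \frac{\mathrm d}{\mathrm dt}|y|\ge\frac{\Theta V}{40},\qquad |X_\alpha-X_\beta|\ge\tfrac14V^{-3/4}\quad\text{for }\{\alpha,\beta\}\in\cP .
\end{equation}
On this interval $|y|\ge\Theta\delta/2+\Theta V(t-t_1)/40$, and bodies in different clusters are at distance at least $\delta$. For large $\Theta$ and $V$,
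\begin{equation}\label{eq:impulse-dep}
\int_{t_1}^{t^*}|\ddot X_\alpha|\ud t\le C_m\int_{t_1}^{t^*}\big(|y|^{-2}+V^{3/2}\big)\ud t\le C_m\big(\Theta^{-2}V+V^{-1/2}\big)\le\frac V2 .
\end{equation}
The second derivative of $|y|$ is at least $-|\ddot y|$. Hence~\eqref{eq:t1} and~\eqref{eq:impulse-dep} improve the second inequality of~\eqref{eq:boot-dep}. For large $\Theta$ we have $K>C_0V^2$, so~\eqref{eq:energy} improves the first inequality to $\diam B<\delta$.

On $[t_1,t_1+h]\subset I$ the third inequality is strict, by (R1) and because the record is not crowded. Thus $t^*\ge t_1+h$. By (R1), the mean velocity of $X_\alpha$ over $[t_1,t_1+h]$ is $O(V)$. By~\eqref{eq:impulse-dep}, $|\dot X_\alpha|\lesssim V$ on all of $[t_1,t^*)$. The centers therefore move by $O(V^{-1})$, which improves the third inequality on the whole interval.

It follows that $t^*=\min(t_1+V^{-2},T_+)$. The case $t^*=T_+$ is excluded by (R2), since $B$ would be the only pair to come closer than $\delta$ after time $e$. So $t^*=t_1+V^{-2}$.

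\textbf{Step 3.} At time $t_1$ we have $|y|\lesssim\delta$, and hence $|y\wedge w|\lesssim V^{-1}$. On $[t_1,t^*)$ we have $|y|\lesssim V^{-1}$ and
\[
|y\wedge\ddot y|\lesssim\delta|y|^{-2}+|y|V^{3/2}.
\]
The integral of the right side is $O(V^{-1})$, so $|y\wedge w|\lesssim V^{-1}$ throughout. Finally, $|y|$ increases from $O(\delta)$ to at least $\Theta/(40V)>2/V$, at speed $O(V)$. It therefore spends time $\gtrsim V^{-2}$ in $[V^{-1},2V^{-1}]$. At these times all conditions of Definition~\ref{def:departure} hold.
\end{proof}

\section{The flight after a departure}\label{sec:flight}

\subsection{Clear states}

To a departure state we associate variables as in Section~\ref{ssec:volume}. Let
\[
M_0=\mu:=M_1+M_2,\qquad \kappa_1:=M_2/\mu,\qquad \kappa_2:=-M_1/\mu,
\]
and let $Z$ be the center of mass of clusters $1$ and $2$. Thus $X_\alpha=Z+\kappa_\alpha y$ for $\alpha=1,2$. Let $a:=a(y,w)$ be given by~\eqref{eq:a}, and put $\tau_0:=y\cdot a/|a|^2$. By~\eqref{eq:a-bounds} we have $|a|\simeq V$ and $|y\wedge a|\lesssim V^{-1}$. Hence
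\begin{equation}\label{eq:tau0}
|\tau_0|\lesssim V^{-2},\qquad |y-\tau_0a|\lesssim\delta .
\end{equation}
For $\alpha=3,4,5$ define
\begin{equation}\label{eq:shear}
v_\alpha:=\dot X_\alpha-\dot Z,\qquad x_\alpha:=X_\alpha-Z-\tau_0v_\alpha .
\end{equation}
The vectors $x_P,v_P$ and the bivectors $J_P$ are then given by~\eqref{eq:pairs}. They satisfy
\begin{equation}\label{eq:ranges}
V^{-3/4}\lesssim|x_P|\lesssim V,\qquad |v_P|\lesssim V,\qquad |J_P|\lesssim V^2 .
\end{equation}

\begin{defn}[Clear state]
A pair $P\in\cP$ is \emph{remote} if $|x_P|\ge(1+|v_P|)\log V$. A departure state is \emph{clear} if
\begin{align}
|J_P||J_Q|&\ge|x_P|\log V&&\text{for all distinct }P,Q\in\cP,\label{eq:clear1}\\
|J_P||v_P|&\ge\log^2V&&\text{for all }P\in\cP\text{ that are not remote.}\label{eq:clear2}
\end{align}
\end{defn}

The passage of the pair $Q$ changes velocities by about $1/|J_Q|$. Condition~\eqref{eq:clear1} says that this is small compared with the transverse velocity $|J_P|/|x_P|$ of every other pair.

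\subsection{Absence of further encounters}

\begin{prop}\label{prop:flight}
Let $V$ be large, and let a solution be in a clear departure state at time $0$. Then bodies in different clusters remain at distance at least $\delta$ on $[0,\min(T,T_+))$.
\end{prop}

\begin{proof}
The symbols $x_\alpha,v_\alpha,x_P,v_P,J_P,\tau_0$ refer to time $0$, while $X_\alpha,Z,y,w$ depend on time. We remove the mutual attraction of clusters $1$ and $2$ by introducing corrected centers $Y_\alpha(t)$. They are defined by $Y_\alpha(0):=Z(0)+x_\alpha+\tau_0v_\alpha$ and
\[
\dot Y_\alpha=\dot Z+\kappa_\alpha\,a(y,w)\quad(\alpha=1,2),\qquad \dot Y_\alpha=\dot X_\alpha\quad(\alpha=3,4,5).
\]
For $P=\{\alpha,\beta\}\in\cP$ with $\alpha<\beta$, let $Y_P:=Y_\alpha-Y_\beta$. By~\eqref{eq:tau0} and~\eqref{eq:ranges},
\[
\dot Y_P(0)=v_P,\qquad Y_P(0)\wedge\dot Y_P(0)=J_P,\qquad |Y_P(0)|\simeq|x_P| .
\]
Note that~\eqref{eq:clear1} implies $J_P\ne0$ and $v_P\ne0$. Set $t_P:=4|Y_P(0)|/|v_P|$.

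We work on the largest initial subinterval of $[0,\min(T,T_+))$ on which the following conditions hold.
\begin{enumerate}
\item[(B1)] $\diam B\le2\delta$ and $|w(t)-w(0)|\le\frac1{10}|w(0)|$.
\item[(B2)] If $P$ is remote, then $|Y_P(t)-Y_P(0)|\le\frac12|Y_P(0)|$.
\item[(B3)] If $P$ is not remote, then $|\dot Y_P(t)-v_P|\le\frac12|v_P|$. If in addition $t\le t_P$, then $|Y_P\wedge\dot Y_P-J_P|\le\frac12|J_P|$.
\end{enumerate}
All time integrals below are restricted to this interval. We show that the conclusion holds on it, and that each condition holds with a better constant. The proposition then follows by continuity.

\textbf{Step 1.} (The departing pair.) The angle between $y(0)$ and $w(0)$ is $O(1/V)$. By (B1), both $y(t)$ and $w(t)$ stay in the convex cone of half-angle $\pi/6$ around $w(0)$. Hence
\[
y\cdot w\ge0,\qquad |w|\simeq V,\qquad |y(t)|\gtrsim V^{-1}+Vt,
\]
and Lemma~\ref{lem:kepler} applies. By~\eqref{eq:tau0} and~\eqref{eq:a-bounds},
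\[
|Y_\alpha-X_\alpha|\lesssim\delta+\int_0^T\frac{\mathrm dt}{1+V^2t}\lesssim\delta\log V .
\]
So every body is within $O(\delta\log V)$ of the corrected center of its cluster.

\textbf{Step 2.} (The other pairs.) Suppose that $P$ is not remote, and put $b_P:=|J_P|/|v_P|$. Then $b_P\le|Y_P(0)|$, and~\eqref{eq:clear2} gives $b_P\gtrsim\delta\log^2V$. By (B3), the coordinate $s_P:=Y_P\cdot v_P/|v_P|$ increases at rate at least $|v_P|/2$. For $t\le t_P$, condition (B3) gives
\[
b_P/3\le|Y_P(t)|\le7|Y_P(0)|\lesssim|x_P| .
\]
For $t\ge t_P$ we have $s_P\ge|Y_P(0)|\ge b_P$. Thus $|Y_P|\gtrsim b_P+|s_P|$ at all times. Taking $s_P$ as the variable of integration, we obtain
\begin{equation}\label{eq:impulses}
\int\frac{\mathrm dt}{|Y_P|^2}\lesssim\frac1{|J_P|},\qquad \int_{t\le t_P}\frac{\mathrm dt}{|Y_P|}\lesssim\frac{\log V}{|v_P|}.
\end{equation}
If $P$ is remote, then $|Y_P|\simeq|x_P|$ by (B2). So $\int|Y_P|^{-2}\ud t\lesssim|x_P|^{-2}\le1/|J_P|$, and the first bound of~\eqref{eq:impulses} holds in this case too.

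In all cases $|Y_P|\gtrsim\delta\log^2V$. Together with Step 1, this shows that bodies in different clusters are at distance at least $\delta$. It also shows that, for $P\in\cP$, the distances between the bodies of its two clusters are comparable to $|Y_P|$.

\textbf{Step 3.} (Equations of motion.) Let $g_\alpha$ be the acceleration of $X_\alpha$ due to the clusters $\beta$ with $\{\alpha,\beta\}\in\cP$. By Steps 1 and 2,
\[
g_\alpha=\sum_{\beta:\{\alpha,\beta\}\in\cP}\Big(M_\beta\frac{Y_\beta-Y_\alpha}{|Y_\beta-Y_\alpha|^3}+O\Big(\frac{\delta\log V}{|Y_\beta-Y_\alpha|^3}\Big)\Big).
\]
We have $\ddot Y_\alpha=g_\alpha$ for $\alpha\ge3$. Moreover,
\[
\mu\ddot Z=M_1g_1+M_2g_2,\qquad \ddot y=-\mu\frac y{|y|^3}+g_1-g_2+O\Big(\frac{\delta^2}{|y|^4}\Big).
\]
The last error is present only if the binary is cluster $1$ or $2$. It is quadratic in $\delta$ because the linear term of the Taylor expansion about the center of mass of $B$ vanishes.

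Now $\ddot Z+\kappa_\alpha(g_1-g_2)=g_\alpha$ for $\alpha=1,2$. Lemma~\ref{lem:kepler} therefore gives, for these $\alpha$,
\[
\ddot Y_\alpha=g_\alpha+O\Big(\frac1V\sum_{Q\in\cP}\frac1{|Y_Q|^2}+\frac{\delta^2}{|y|^4}\Big).
\]
Consequently, for $P=\{\alpha,\beta\}\in\cP$,
\begin{equation}\label{eq:YP}
\ddot Y_P=-(M_\alpha+M_\beta)\frac{Y_P}{|Y_P|^3}+O\Big(\frac{\delta\log V}{|Y_P|^3}+\frac1{V|Y_P|^2}+F_P\Big),
\end{equation}
where
\[
F_P:=\sum_{Q\in\cP\setminus\{P\}}\frac1{|Y_Q|^2}+\frac{\delta^2}{|y|^4}.
\]
By Step 1, $\int\delta^2|y|^{-4}\ud t\lesssim V^{-2}$, and by~\eqref{eq:ranges} this is $O(1/|J_Q|)$ for every $Q$. So~\eqref{eq:impulses} and~\eqref{eq:clear1} yield
\begin{equation}\label{eq:FP}
\int F_P\ud t\lesssim\sum_{Q\ne P}\frac1{|J_Q|}\lesssim\frac{|J_P|}{|x_P|\log V}\le\frac{|v_P|}{\log V}.
\end{equation}

\textbf{Step 4.} (Improvement of the conditions.) Suppose that $P$ is not remote. By~\eqref{eq:impulses}--\eqref{eq:FP} and~\eqref{eq:clear2},
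\[
|\dot Y_P-v_P|\lesssim\frac1{|J_P|}+\frac{|v_P|}{\log V}\lesssim\frac{|v_P|}{\log V}.
\]
The main term of~\eqref{eq:YP} exerts no torque. So for $t\le t_P$,
\[
|Y_P\wedge\dot Y_P-J_P|\lesssim\frac{\delta\log V}{|J_P|}+\frac{\log V}{V|v_P|}+|x_P|\int F_P\ud t\lesssim\frac{|J_P|}{\log V}.
\]
In the last inequality we used~\eqref{eq:FP}, \eqref{eq:clear2}, and its consequence $|J_P|\gtrsim V^{-1}\log^2V$. This improves (B3).

If $P$ is remote, then $|\dot Y_P-v_P|\lesssim|x_P|^{-2}+|v_P|/\log V$. Since $t\le T$,
\[
|Y_P(t)-Y_P(0)|\lesssim1+|v_P|\le|x_P|/\log V,
\]
which improves (B2).

Finally, \eqref{eq:clear1} and~\eqref{eq:ranges} give $1/|J_Q|\lesssim V/\log V$ for every $Q$. Hence
\[
|w(t)-w(0)|\lesssim\int\Big(\frac1{|y|^2}+\sum_{Q\in\cP}\frac1{|Y_Q|^2}\Big)\ud t\lesssim\frac V{\log V}.
\]
In particular $|w|\ge\Theta V/50$, so $K>C_0V^2$ for large $\Theta$. By~\eqref{eq:energy} and Step 2, $\diam B<\delta$. This improves (B1).
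\end{proof}

\section{Conclusion of the proof}

\subsection{The volume of the remaining departure states}

Let $\cE_V$ be the set of points of phase space which, for some labelled partition, are departure states that are not clear.

\begin{lem}\label{lem:not-clear}
For large $V$ we have $|\cE_V|\lesssim V^{11/2-2d}\log^7V$.
\end{lem}

\begin{proof}
Fix the labelled partition. As coordinates we use the relative position and velocity $(\xi,\eta)$ in the binary, the pair $(y,w)$, and the variables $(x_\alpha,v_\alpha)_{\alpha=3,4,5}$ of~\eqref{eq:shear}. For fixed $(y,w)$, the shear in~\eqref{eq:shear} preserves volume. It also preserves $\Lambda$, because the matrix $g$ is symmetric. In particular, phase volume is a constant multiple of Lebesgue measure in these coordinates.

In a departure state the binary is the closest pair, so $|\eta|^2\lesssim K\lesssim1/|\xi|$. Hence $|\xi\wedge\eta|\lesssim1$. Since $L-\Lambda$ is a fixed linear combination of $\xi\wedge\eta$ and $y\wedge w$, we have $|\Lambda|\lesssim1$. We replace the constraint on $L$ by this constraint, and estimate the three sets of variables in turn.

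\textbf{Step 1.} When all other variables are fixed, $|H|\le C_1$ confines $|\eta|^2$ to an interval of bounded length. So $\eta$ ranges over a set of volume $O(|\xi|^{-(d-2)/2})$. Integration over $|\xi|\le\delta$ gives the factor $O(V^{-d-2})$.

\textbf{Step 2.} The vector $y$ ranges over a set of volume $O(V^{-d})$. The component of $w$ along $y$ is $O(V)$, and its orthogonal component is $O(1)$. This gives the factor $O(V^{1-d})$.

\textbf{Step 3.} Fix $(y,w)$, and hence $a$. If~\eqref{eq:clear2} fails for $P$, then
\[
|J_P|(|x_P|+|v_P|)\lesssim\log^3V .
\]
Indeed, if $|v_P|\ge1$ then $|x_P|\le2|v_P|\log V$, and if $|v_P|\le1$ then $|J_P|\le|x_P|\le2\log V$.

Divide $x_\alpha,v_\alpha$ and $a$ by $V$. A state that is not clear then lies in one of the finitely many sets appearing in~\eqref{eq:vol2} and~\eqref{eq:vol3}, with
\[
\gamma\simeq V^{-2},\qquad \epsilon\simeq V^{-3}\log^3V,\qquad |a|\simeq1 .
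\]

The bounds of Lemma~\ref{lem:volume} also hold for the section of these sets at a fixed $a$ with $|a|\simeq1$. To see this, let $R\in O(d)$ and $\lambda\in[1,2]$. The map $(x,v)\mapsto(Rx,\lambda Rv)$ has Jacobian at least one in absolute value. It sends the section at $a$ into the section at $\lambda Ra$ of the corresponding set with parameters $2\bB$, $2\gamma$, $4\epsilon$. Averaging over $\lambda Ra$ in the shell of radii $|a|$ and $2|a|$ gives the assertion.

We take $\theta=11/6$ and undo the scaling. The variables $(x_\alpha,v_\alpha)$ contribute at most a constant times
\[
V^{6d}\,V^{-2(3d-6)}\,V^{-11/2}\log^7V=V^{13/2}\log^7V .
\]
The product of the three factors is the claimed bound.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $A_V\subset A$ be the set of initial conditions for which $V$ is a record. Take $V$ large, and consider a point of $A_V$ whose record is not crowded.

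Let $t$ be one of the times given by Lemma~\ref{lem:departure}. Suppose that the departure state at time $t$ were clear. Since $T_+\le T$, that lemma and Proposition~\ref{prop:flight} would keep bodies in different clusters at distance at least $\delta$ on all of $[t_1,T_+)$. This contradicts (R2), because $t_1\le e_V$.

The solution therefore spends time $\gtrsim V^{-2}$ in $\cE_V$. By Lemmas~\ref{lem:occupation} and~\ref{lem:not-clear}, all such initial conditions lie in a set of measure $O(V^{15/2-2d}\log^7V)$. We add the crowded records by Lemma~\ref{lem:crowded}. Since $d\ge4$, the set $A_V$ is contained in a measurable set of measure
\[
O\big(V^{15/2-2d}\log^7V+V^{31/4-2d}\big)=O(V^{-1/4}).
\]
These bounds are summable over dyadic $V$. By Lemma~\ref{lem:record}, every point of $A$ belongs to infinitely many of the sets $A_V$. The Borel--Cantelli lemma gives $|A|=0$, and the theorem follows.
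\end{proof}

\end{document}
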